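\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage[T1]{fontenc}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newtheorem*{remark}{Remark}

\title{The Gleason problem on pseudoconvex Hartogs domains with $C^k$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every integer $k\ge1$ we construct a bounded pseudoconvex Hartogs domain $\Omega\subset\C^{2k+3}$ with $C^k$ boundary on which the Gleason problem has a negative answer, both for $A(\Omega)$ and for $H^\infty(\Omega)$. The domain has a plurisubharmonic defining function, and polynomials are dense in $A(\Omega)$. As an application, we show that the maximal ideal of $A(\Omega)$ at a certain interior point is not finitely generated.
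\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain and $p\in\Omega$. We write $H^\infty(\Omega)$ for the algebra of bounded holomorphic functions on $\Omega$, and $A(\Omega)=\mathcal O(\Omega)\cap C(\overline\Omega)$. The Gleason problem \cite{Gl} asks whether every $F$ in one of these algebras with $F(p)=0$ can be written as
\begin{equation}\label{eq:G}
F=\sum_{i=1}^n(z_i-p_i)\,g_i,
\end{equation}
with $g_1,\dots,g_n$ in the same algebra.

Leibenzon solved the problem on the ball (see \cite{He}). For strongly pseudoconvex domains it was solved by Kerzman--Nagel \cite{KN}, Lieb \cite{Li} and \O vrelid \cite{Ov}. Among weakly pseudoconvex domains, the answer is positive for convex and $\C$-convex domains with $C^{1+\alpha}$ boundary (see \cite{Gr}, \cite{BF1}, \cite{LW}). It is also positive for domains in $\C^2$ that have real-analytic boundary \cite{FO} or are of finite type \cite{No}. Backlund and F\"allstr\"om \cite{BF2} found pseudoconvex counterexamples, but these have irregular boundaries.

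Sup-norm estimates for $\db$ and the corona theorem can fail on smooth pseudoconvex domains (see \cite{Si1}, \cite{Si2}, and \cite{Du} for the failure of such estimates in finite type). This does not decide \eqref{eq:G}, because there the divisors $z_i-p_i$ are fixed and are linear. So the following question has remained open.

\begin{problem}\label{pb}
Let $\Omega$ be a bounded pseudoconvex domain with $C^2$ boundary. Is the Gleason problem solvable in $A(\Omega)$ or in $H^\infty(\Omega)$? If not, is there a $k$ for which a $C^k$ boundary suffices?
\end{problem}

Our main result answers both questions in the negative.

\begin{theorem}\label{th:main}
Let $k\ge1$ and $n\ge2k+3$. There exist a bounded pseudoconvex Hartogs domain $\Omega\subset\C^n$, a point $p\in\Omega$ and a number $s<\infty$ with the following properties.
\begin{enumerate}
\item $\Omega$ has a defining function of class $C^k$ which is a plurisubharmonic (psh) exhaustion of $\C^n$. In particular, $\overline\Omega$ is polynomially convex.
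\item There is $F\in A(\Omega)$ with $F(p)=0$ for which \eqref{eq:G} has no solution with $g_i\in\mathcal O(\Omega)\cap L^s(\Omega)$. In particular, it has no bounded holomorphic solution.
\end{enumerate}
\end{theorem}

\begin{remark}
We know of no earlier counterexample whose boundary is even $C^1$. Solutions in $L^2$ always exist, by Skoda's theorem \cite{Sk}. The dimension of our examples grows with $k$, and we do not settle the case of $C^\infty$ boundaries.
\end{remark}

No other finite set of generators works either.

\begin{corollary}\label{co:main}
The domain in Theorem \ref{th:main} can be chosen so that polynomials are dense in $A(\Omega)$ and the maximal ideal $\mathfrak m_p=\{F\in A(\Omega):F(p)=0\}$ is not finitely generated.
\end{corollary}

We use two standard steps. The first, as in the work of Chen, Forn\ae ss and Wu \cite{CFW} on Bergman completeness, is to translate a question on a Hartogs domain into a question on weighted holomorphic functions on its base. The second is to produce these functions by cutting off near the boundary and correcting with an $L^2$ estimate, which involves comparing two nearby psh weights. Here the statement needed on the base is the following. We write $\|\cdot\|_K$ for the sup norm on $K$.

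\begin{theorem}\label{th:base}
Let $m\ge2$. There exist
\begin{itemize}
\item a number $\theta\in(0,1)$ with $1/\theta\in\mathbb Z$,
\item a psh function $\Phi\in C^{m-1}(\C^{2m})$ with $\Phi(0)<0$ and $\Phi(x)=|x|^2-3m$ for large $|x|$,
\item compact sets $K_j\subset\{\Phi\le-\theta^j/2\}$ and probability measures $\mu_j$ on $K_{2j}$,
\end{itemize}
such that the following statements hold.
\begin{enumerate}
\item If $H=\sum_{i=1}^{2m}z_ig_i$, where the $z_i$ are the coordinates of $\C^{2m}$ and the $g_i$ are holomorphic near $K_{2j}$, then
$$
\Big|\int H\,d\mu_j\Big|\le 3m\,2^{-j/m}\max_i\|g_i\|_{K_{2j}}.
$$
\item For every ball $B\supset\{\Phi\le0\}$ there are a constant $C$ and functions $f_j$, $j\ge2$, holomorphic near $\overline B$, such that
$$
|f_j|\le Cj^{4m}\exp(j^2\theta^{-j}\Phi)\ \text{ on }\overline B,\qquad f_j(0)\to0,\qquad \int f_j\,d\mu_j\to1 .
$$
\end{enumerate}
\end{theorem}

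The obstruction in (1) is already present on the basin of attraction of a homogeneous map $P$ of $\C^2$ of degree $d$; see the Appendix. That basin has a rough boundary. To gain regularity, we replace the iteration $x_{j+1}=P(x_j)$ by the recursion
$$
x_{j+1}=P(x_j)+\e x_{j+m},
$$
and view it as a polynomial map $T$ of $\C^{2m}$. The new map keeps the obstruction, but it expands lengths by only about $d^{1/m}$. Our weight is multiplied by about $1/d$ at each step, so it has $m-1$ continuous derivatives.

Trading dimension for smoothness in this way goes back to Whitney \cite{Wh} and to Assouad's embeddings \cite{As}. The map $T$ is a non-invertible relative of the shift-like maps of \cite{BP}. The weight is modelled on dynamical Green functions (see \cite{HP}).

\section{Preliminaries}

We need two classical $L^2$ theorems.

\begin{theorem}[\cite{Ho}, \cite{OT}]\label{th:L2}
Let $B\subset\C^N$ be a ball. There is a constant $C$ such that the following holds for every psh function $\phi$ on $B$.
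\begin{enumerate}
\item If $v$ is a smooth $\db$-closed $(0,1)$-form with $\int_B|v|^2e^{-\phi}<\infty$, then there is a smooth $u$ with $\db u=v$ and $\int_B|u|^2e^{-\phi}\le C\int_B|v|^2e^{-\phi}$.
\item If $y\in B$ and $\phi(y)>-\infty$, then there is $h\in\mathcal O(B)$ with $h(y)=1$ and $\int_B|h|^2e^{-\phi}\le Ce^{-\phi(y)}$.
\end{enumerate}
\end{theorem}

For $u\in C^1$ one has (see \cite{HW})
$$
|u(x)|\le C\Big(r^{-N}\|u\|_{L^2(B(x,r))}+r\sup_{B(x,r)}|\db u|\Big).
$$
Taking $r$ comparable to $1/t$, we obtain the following lemma.

\begin{lemma}\label{lm:point}
Let $E$ be a compact subset of an open set $U\subset\C^N$, and let $\phi$ be Lipschitz on $U$. There is a constant $C$ such that, for all $t\ge1$ and $u\in C^1(U)$,
$$
\|ue^{-t\phi}\|_E\le C\big(t^N\|ue^{-t\phi}\|_{L^2(U)}+\|e^{-t\phi}\db u\|_U\big).
$$
\end{lemma}

Fix a smooth even convex function $\kappa$ on $\mathbb R$ with $\kappa(t)=|t|$ for $|t|\ge1/2$. Define the regularized maximum
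$$
M(s,t)=\tfrac12\big(s+t+\kappa(s-t)\big).
$$
It is symmetric and convex, and its first partial derivatives lie in $[0,1]$. Hence $M(u,v)$ is psh whenever $u$ and $v$ are. It equals $\max\{s,t\}$ if $|s-t|\ge1/2$. By monotonicity,
\begin{equation}\label{eq:M}
\max\{s,t\}\le M(s,t)\le\max\{s,t\}+\tfrac12,\qquad M(s,t)\le\max\{t,-\tfrac12\}\ \text{ if } s\le-1.
\end{equation}

We now introduce the polynomial map. Fix $m\ge2$ and put
$$
R=e^{32},\qquad \e=\frac1{4R},\qquad \theta=\frac{16}d .
$$
Here $d$ is a multiple of $16$. It will be subject to finitely many conditions, all of which hold once $d$ is large in terms of $m$. For $z=(a,b)\in\C^2$ let
$$
P(z)=\big(a^d,\ 8(b^d-a^d)\big).
$$
Then $\frac12\max\{|a|,|b|\}^d\le|P(z)|\le17|z|^d$. For large $d$ it follows that
\begin{equation}\label{eq:P}
\begin{aligned}
|P(z)|\le3&\ \Longrightarrow\ |z|<3/2\ \text{ and }\ \|DP(z)\|\le70d,\\
|P(z)|\ge1/4&\ \Longrightarrow\ |z|>1/2 .
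\end{aligned}
\end{equation}
We write points of $\C^{2m}$ as $x=(x_0,\dots,x_{m-1})$ with $x_l=(a_l,b_l)\in\C^2$, and set
$$
x_m=(a_m,b_m):=\frac{x_1-P(x_0)}{\e},\qquad T(x)=(x_1,\dots,x_m).
$$
Thus $x_m$ is a polynomial function of $x$, and
\begin{equation}\label{eq:T}
a_0^d=a_1-\e a_m,\qquad b_0^d=(a_1-\e a_m)+\tfrac18(b_1-\e b_m).
\end{equation}
So $T$ is the map $x\mapsto(a_0^d,b_0^d,x_1,\dots,x_{m-1})$ followed by a linear automorphism. In particular $T$ is proper and surjective. Its fibres are the orbits of the group $G$ which multiplies $a_0$ and $b_0$ by $d$-th roots of unity. We denote the iterates of $T$ by $T^j$.

\section{Proof of Theorem \ref{th:base}}

We first construct the weight. Choose a smooth convex nondecreasing function $\omega$ on $[0,\infty)$ which vanishes on $[0,3/2]$, satisfies $\omega(2)=32$, and is affine near infinity. Define
$$
\psi(x)=\log|P(x_0)|+\tfrac12\log(1+|x_m|^2)+\sum_{l=1}^{m-1}\omega(|x_l|)-3 .
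$$
This function is psh on $\C^{2m}$, is smooth on $\{x_0\ne0\}$, and grows at most linearly. Since $P(x_0)=x_1-\e x_m$, we have
\begin{equation}\label{eq:neg}
\psi(x)\le-1\qquad\text{if } |x_l|\le3/2\text{ for }1\le l\le m .
\end{equation}
Put
$$
Q=\{x:\ |x_1|\ge1/2,\ \ |x_l|\le2\ (1\le l\le m-1),\ \ |x_m|\le R\},
$$
and let $V$ be the open set defined by the corresponding strict inequalities. On $Q$ we have $1/4\le|P(x_0)|\le9/4$. By \eqref{eq:P}, $Q$ is compact and $1/2<|x_0|<3/2$ on $Q$.

If $Tx\in Q$, then these bounds give $1/2<|x_1|<3/2$, and also $|x_l|\le2$ for $2\le l\le m$. Therefore
\begin{equation}\label{eq:inv}
T^{-1}(Q)\subset Q .
\end{equation}

\begin{proposition}\label{pr:weight}
If $d$ is large, there is a psh function $\varphi$ on $\C^{2m}$, of class $C^{m-1}$ on $\{x_0\neq0\}$, such that $\psi\le\varphi\le\psi+30$ and
\begin{equation}\label{eq:fix}
\varphi=M(\psi,\theta\,\varphi\circ T)\ \text{ on }Q,\qquad\varphi=\psi\ \text{ outside }V .
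\end{equation}
Moreover, $\theta\,\varphi\circ T<\psi-3$ on $Q\setminus V$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Both $\psi$ and $\psi\circ T$ are smooth near $Q$. On $Q$ we have
\begin{equation}\label{eq:low}
\psi\ge-5+\log^+|x_m|+\sum_{l=1}^{m-1}\omega(|x_l|).
\end{equation}
On $Q$ we also have $|x_m\circ T|\le(R+17|x_1|^d)/\e$. This gives
$$
\psi\circ T\le d\log|x_1|+d\log^+|x_1|+C\quad\text{on }Q,
$$
with $C$ independent of $d$. Hence, for large $d$,
$$
\theta(\psi\circ T+30)\le23\ \text{ on }Q,\qquad \theta(\psi\circ T+30)\le-11\ \text{ on }Q\cap\{|x_1|=1/2\}.
$$
At a point of $Q\setminus V$, either $|x_1|=1/2$ and $\psi\ge-5$, or else $\psi\ge27$ by \eqref{eq:low}. In both cases
\begin{equation}\label{eq:glue}
\theta(\psi\circ T+30)<\psi-3 .
\end{equation}
By continuity, \eqref{eq:glue} holds in a neighbourhood of $Q\setminus V$.

\emph{Step 2.} Let $\varphi_0=\psi$, and define
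$$
\varphi_{j+1}=M(\psi,\theta\,\varphi_j\circ T)\ \text{ on }V,\qquad\varphi_{j+1}=\psi\ \text{ elsewhere}.
$$
Suppose that $\varphi_j$ is psh, is smooth on $\{x_0\ne0\}$, and satisfies $\psi\le\varphi_j\le\psi+30$. By \eqref{eq:glue}, $\varphi_{j+1}=\psi$ near $Q\setminus V$, and this set contains $\partial V$. Since $T(Q)\subset\{x_0\ne0\}$, the function $\varphi_{j+1}$ is psh and is smooth on $\{x_0\neq0\}$. On $V$ we have
$$
\psi\le\varphi_{j+1}\le\max\{\psi,23\}+\tfrac12\le\psi+30 .
$$
So the three properties hold for all $j$.

\emph{Step 3.} Put $\lambda=(100d/\e)^{1/m}$. For large $d$ we have $1<\lambda\le30d$ and
$$
\theta\lambda^{m-1}=16\,(100/\e)^{1-1/m}d^{-1/m}<1 .
$$
Give $\C^{2m}$ the norm $\|\xi\|=\max_l\lambda^{-l}|\xi_l|$. We have
$$
DT(x)\xi=\big(\xi_1,\dots,\xi_{m-1},(\xi_1-DP(x_0)\xi_0)/\e\big).
$$
For $x\in Q$, the last entry has length at most $\e^{-1}(\lambda+70d)\|\xi\|\le\lambda^m\|\xi\|$, by \eqref{eq:P}. Thus $\|DT\|\le\lambda$ on $Q$.

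Let $[u]_r$ be the supremum over $Q\cup T(Q)$ of the norm of the multilinear form $D^ru$, computed with respect to $\|\cdot\|$. For $r\ge1$, the chain rule gives on $V$
\begin{equation}\label{eq:chain}
D^r\varphi_{j+1}=\theta\,\partial_2M(\psi,\theta\,\varphi_j\circ T)\cdot\big((D^r\varphi_j)\circ T\big)(DT,\dots,DT)+E_r .
\end{equation}
Here $E_r$ is a smooth function, independent of $j$, of $x\in Q$ and of the derivatives of $\varphi_j$ of order less than $r$ at $Tx$. Outside $V$, all derivatives of $\varphi_{j+1}$ agree with those of $\psi$.

The sequence $[\varphi_j]_0$ is bounded. Let $1\le r\le m-1$, and suppose that the sequences of lower order are bounded. Then \eqref{eq:chain} yields
$$
[\varphi_{j+1}]_r\le\theta\lambda^r[\varphi_j]_r+C_r .
$$
Since $\theta\lambda^r<1$, the sequence $[\varphi_j]_r$ is bounded too.

The numbers $\Delta_r=\limsup_{i,j\to\infty}[\varphi_i-\varphi_j]_r$ are therefore finite for $r\le m-1$. The definition of $\varphi_{j+1}$ gives $\Delta_0\le\theta\Delta_0$, so $\Delta_0=0$. If $\Delta_0=\dots=\Delta_{r-1}=0$, then \eqref{eq:chain} gives $\Delta_r\le\theta\lambda^r\Delta_r$, so $\Delta_r=0$. Hence $\varphi_j-\psi$ converges uniformly, together with its derivatives up to order $m-1$. The function $\varphi=\lim\varphi_j$ has all the stated properties.
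\end{proof}

Combining \eqref{eq:inv} and \eqref{eq:fix}, we get
\begin{equation}\label{eq:scale}
\varphi\ge\theta^j\,\varphi\circ T^j\qquad\text{on }T^{-j}(Q).
\end{equation}
We define
$$
\Phi=M(|x|^2-3m,\ \varphi).
$$
This function is psh and $\Phi\ge\varphi$. It equals $|x|^2-3m$ near $\{x_0=0\}$, where $\varphi$ tends to $-\infty$, and also for large $|x|$. In particular $\Phi\in C^{m-1}(\C^{2m})$ and $\Phi(0)<0$.

Next, let $K_0$ be the bidisc given by
$$
|a_0|\le2/3,\qquad|b_0|\le2/3,\qquad x_1=\dots=x_{m-1}=0,
$$
and let $\Gamma_0\subset K_0$ be the torus $|a_0|=|b_0|=2/3$. Put $K_j=T^{-j}(K_0)$ and $\Gamma_j=T^{-j}(\Gamma_0)$.

\begin{lemma}\label{lm:K}
If $d$ is large, the following holds for all $j\ge0$.
\begin{enumerate}
\item On $K_j$ we have $|x_l|\le3/2$ for $0\le l\le m$, and $\Phi\le-\theta^j/2$.
\item On $\Gamma_{j+1}$ we have $|b_0|^{d-1}\ge1/3$.
\end{enumerate}
\end{lemma}

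\begin{proof}
On $K_0$ we have $|x_0|<0.95$, so $|x_m|\le17(0.95)^d/\e\le3/2$ for large $d$. If $x\in K_{j+1}$, then $x_1,\dots,x_m$ are the coordinates of a point of $K_j$. By induction they have length at most $3/2$. Then $|P(x_0)|\le2$, and $|x_0|<3/2$ by \eqref{eq:P}.

By \eqref{eq:neg}, it follows that $\psi\le-1$ on every $K_j$. Since $K_0\cap V=\emptyset$, we have $\varphi\le-1$ on $K_0$. Now \eqref{eq:fix} and \eqref{eq:M} give $\varphi\le-\theta^j/2$ on $K_j$, by induction. As $|x|^2-3m\le-1$ on $K_j$, another use of \eqref{eq:M} gives the same bound for $\Phi$.

For (2), assume that $|a_0|\ge2/3$ on $\Gamma_j$, which is true for $j=0$. Then $|a_1|\ge2/3$ on $\Gamma_{j+1}$. There \eqref{eq:T} gives
$$
|a_0|^d\ge\tfrac23-\tfrac32\e>\tfrac12,\qquad|b_0|^d\ge\tfrac23-\tfrac32\e-\tfrac3{16}(1+\e)>\tfrac13 .
$$
The first inequality shows that $|a_0|\ge2/3$ on $\Gamma_{j+1}$, which continues the induction. The second implies (2).
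\end{proof}

From now on $d$ is fixed, and constants may depend on it.

For $g$ holomorphic near $K_{i+1}$, define $\cL g$ and $\cL'g$ by
$$
(\cL g)(Tx)=\frac1{d^2}\sum_{\zeta\in G}g(\zeta x),\qquad(\cL'g)(Tx)=b_0^{-d}\,\cL(b_0g)(Tx).
$$
The function $\cL g$ is holomorphic near $K_i$. So is $\cL'g$, because a $G$-invariant holomorphic function that vanishes on $\{b_0=0\}$ is divisible by $b_0^d$. The value $\cL^jg(y)$ is the integral of $g$ against a probability measure whose support is $T^{-j}(y)$.

\begin{proposition}\label{pr:contract}
Suppose that
$$
H=\sum_{l=0}^{m-1}(a_l\alpha_l+b_l\beta_l),
$$
where the $\alpha_l$ and $\beta_l$ are holomorphic near $K_{i+1}$. Then $\cL H=\sum_l(a_l\alpha'_l+b_l\beta'_l)$, where the $\alpha_l'$ and $\beta_l'$ are holomorphic near $K_i$ and
\begin{equation}\label{eq:contract}
\sum_{l=0}^{m-1}2^{l/m}\|\beta'_l\|_{K_i}\le2^{-1/m}\sum_{l=0}^{m-1}2^{l/m}\|\beta_l\|_{K_{i+1}} .
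\end{equation}
\end{proposition}

\begin{proof}
We first check that $\|g\|_{K_i}=\|g\|_{\Gamma_i}$ for $g$ holomorphic near $K_i$. For every integer $r\ge1$, the function $\cL^i(g^r)$ is bounded by $\|g\|_{\Gamma_i}^r$ on the torus $\Gamma_0$, hence on the bidisc $K_0$. On the other hand, for $y\in K_0$,
$$
\limsup_{r\to\infty}|\cL^i(g^r)(y)|^{1/r}=\max_{T^{-i}(y)}|g| .
$$
This proves the claim. Together with Lemma \ref{lm:K}(2), it shows that for $g$ holomorphic near $K_{i+1}$,
\begin{equation}\label{eq:norms}
\|\cL g\|_{K_i}\le\|g\|_{K_{i+1}},\qquad\|\cL'g\|_{K_i}=\|\cL'g\|_{\Gamma_i}\le3\|g\|_{K_{i+1}} .
\end{equation}

For $1\le l\le m-1$ we have $\cL(a_lg)=a_{l-1}\cL g$ and $\cL(b_lg)=b_{l-1}\cL g$. The function $\cL(a_0g)\circ T$ is divisible by $a_0^d$. So, by \eqref{eq:T}, $\cL(a_0g)$ is a holomorphic multiple of $a_0-\e a_{m-1}$. Again by \eqref{eq:T},
$$
\cL(b_0g)=\Big(a_0-\e a_{m-1}+\tfrac18(b_0-\e b_{m-1})\Big)\cL'g .
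$$
Collecting the coefficients of the $b_l$, we obtain the required decomposition with
$$
\beta_0'=\tfrac18\cL'\beta_0+\cL\beta_1,\qquad\beta_l'=\cL\beta_{l+1}\ \ (1\le l\le m-2),\qquad\beta_{m-1}'=-\tfrac\e8\cL'\beta_0 .
$$
By \eqref{eq:norms}, the left side of \eqref{eq:contract} is at most
$$
\tfrac38(1+2\e)\|\beta_0\|_{K_{i+1}}+2^{-1/m}\sum_{l=1}^{m-1}2^{l/m}\|\beta_l\|_{K_{i+1}} .
$$
Since $\frac38(1+2\e)<\frac12\le2^{-1/m}$, this proves \eqref{eq:contract}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:base}]
Let $y^0\in K_0$ be the point with $x_0=(0,2/3)$. Choose successively $y^{j+1}\in T^{-1}(y^j)$. Then $y^j\in K_j$, and by \eqref{eq:T} all the coordinates $a_l$ vanish at $y^j$. Define $\mu_j$ by
$$
\int g\,d\mu_j=\cL^jg(y^j).
$$
It is a probability measure supported on $T^{-j}(y^j)\subset K_{2j}$.

To prove (1), apply Proposition \ref{pr:contract} $j$ times, passing from $K_{2j}$ to $K_j$, and evaluate at $y^j$. The terms containing the $a_l$ vanish there, and $|b_l|\le3/2$. Since $\sum_l2^{l/m}\le2m$, we obtain (1).

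The proof of (2) takes three steps. Fix a ball $B'$ containing $\overline B\cup Q$. Constants below are independent of $j$.

\emph{Step 1. A smaller weight.} Put
$$
\widetilde\varphi=M(\psi-1,\theta\,\varphi\circ T)\ \text{ on }V,\qquad\widetilde\varphi=\psi-1\ \text{ elsewhere},
$$
and
$$
E=\{x\in Q:\ \theta\varphi(Tx)\ge\psi(x)-3\}.
$$
By Proposition \ref{pr:weight}, $E$ is a compact subset of $V$. Outside $E$ we have $\varphi=\psi$ and $\widetilde\varphi=\psi-1$. It follows that $\widetilde\varphi$ is psh on $\C^{2m}$ and of class $C^1$ near $Q$, and that
\begin{equation}\label{eq:gap}
\widetilde\varphi\le\varphi\ \text{ everywhere},\qquad\widetilde\varphi=\varphi-1\ \text{ outside }E .
\end{equation}
Choose $\chi\in C_c^\infty(V)$ with $0\le\chi\le1$ and $\chi=1$ near $E$.

By Lemma \ref{lm:K}(1) we have $y^1\in Q$. Hence $y^j\in Q$ for all $j\ge1$, by \eqref{eq:inv}. For $j\ge2$, \eqref{eq:scale} and \eqref{eq:low} give
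$$
\theta\varphi(y^{j-1})\ge\theta^{j-1}\varphi(y^1)\ge-5\theta^{j-1}.
$$
Since $\psi(y^j)\le-1$, we conclude that
\begin{equation}\label{eq:y}
y^j\in E,\qquad\widetilde\varphi(y^j)\ge-5\theta^{j-1}\qquad(j\ge2).
\end{equation}

\emph{Step 2. Pulling back and cutting off.} Put $N=j^2$ and $t=N\theta^{-j}$. We apply Theorem \ref{th:L2}(2) with the weight $2N\widetilde\varphi$. In view of \eqref{eq:y}, we get $h\in\mathcal O(B')$ with
$$
h(y^j)=1,\qquad\int_{B'}|h|^2e^{-2N\widetilde\varphi}\le C .
$$
Lemma \ref{lm:point} then gives $|h|\le CN^{2m}e^{N\widetilde\varphi}$ on $Q$.

Define $g=(\chi h)\circ T^j$. This is a smooth function on $\C^{2m}$ with support in $T^{-j}(Q)\subset Q$. It satisfies $g(0)=0$, and $g=1$ on $T^{-j}(y^j)$. On $T^{-j}(Q)$ we have $\|DT^j\|\le C^j$, and by \eqref{eq:scale},
$$
N\,\varphi\circ T^j\le t\varphi\le t\Phi .
$$
The form $\db\chi$ is supported outside $E$. Hence \eqref{eq:gap} yields
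\begin{equation}\label{eq:g}
|g|\le Cj^{4m}e^{t\Phi},\qquad|\db g|\le C^je^{-j^2}e^{t\Phi}.
\end{equation}

\emph{Step 3. Correction.} Solve $\db u=\db g$ on $B'$ by Theorem \ref{th:L2}(1), with the weight $2t\Phi$. The function $\Phi$ is Lipschitz on $B'$, and $t\le C^j$. So \eqref{eq:g} and Lemma \ref{lm:point} give
$$
|u|\le C^je^{-j^2}e^{t\Phi}\quad\text{on }\overline B .
$$
The factor $C^je^{-j^2}$ tends to $0$. Thus $f_j=g-u$ is holomorphic on $B'$, and $|f_j|\le Cj^{4m}e^{t\Phi}$ on $\overline B$. Finally, $\Phi<0$ at the origin and on $K_{2j}$, so $u$ tends to $0$ uniformly there. Therefore $f_j(0)\to0$ and $\int f_j\,d\mu_j\to1$.
\end{proof}

\section{Proofs of Theorem \ref{th:main} and Corollary \ref{co:main}}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Theorem \ref{th:base} with $m=k+1$, and write $z=(x,w)\in\C^{2m}\times\C^{n-2m}$. Choose $r_0$ such that $\Phi=|x|^2-3m$ for $|x|\ge r_0$. Then choose a positive integer $\tau$ such that $\Phi<\tau$ for $|x|\le r_0$. The set $B=\{\Phi<\tau\}$ is a ball centred at $0$, of radius greater than $r_0$. Define
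$$
\rho(x,w)=|w|^2+\Phi(x)/\tau-1,\qquad\Omega=\{\rho<0\},\qquad p=(0,e_1),
$$
where $e_1=(1,0,\dots,0)$.

The function $\rho$ is a $C^k$ psh exhaustion of $\C^n$. Its differential does not vanish where $w\neq0$. At a zero of $\rho$ with $w=0$ we have $x\in\partial B$, and there $d\Phi\ne0$. So $\Omega$ is a pseudoconvex Hartogs domain over $B$ with $C^k$ boundary. Its closure $\{\rho\le0\}$ is polynomially convex (see \cite[Theorem 4.3.4]{Ho}). Moreover $p\in\Omega$, because $\Phi(0)<0$. This proves (1).

On $K_{2j}\times\{e_1\}$ we have $\rho\le-\theta^{2j}/(2\tau)$. So this set lies in $\Omega$, at distance at least $c\,\theta^{2j}$ from $\partial\Omega$. Consider the bounded linear functionals
$$
\Lambda_j(F)=\int F(x,e_1)\,d\mu_j(x)
$$
on the Banach space $\mathfrak m_p$. Choose $s\ge2$ so large that $\theta^{-4n/s}\le2^{1/(2m)}$.

Suppose that $F\in\mathfrak m_p$ satisfies \eqref{eq:G} with $g_i\in\mathcal O(\Omega)\cap L^s(\Omega)$. The mean value inequality gives
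$$
\|g_i\|_{K_{2j}\times\{e_1\}}\le C\theta^{-4nj/s}\|g_i\|_{L^s}\le C\,2^{j/(2m)}\|g_i\|_{L^s}.
$$
When we restrict \eqref{eq:G} to $w=e_1$, only the coordinates of $\C^{2m}$ remain as divisors. Hence Theorem \ref{th:base}(1) implies
\begin{equation}\label{eq:bounded}
\sup_j\,2^{j/(2m)}|\Lambda_j(F)|<\infty .
\end{equation}

On the other hand, let $f_j$ be given by Theorem \ref{th:base}(2) for the ball $B$. The number $t_j=j^2\theta^{-j}$ is an integer, so we may put
$$
F_j(x,w)=f_j(x)\,w_1^{2\tau t_j}-f_j(0)\in\mathfrak m_p .
$$
On $\overline\Omega$ we have $|w_1|^2\le1-\Phi/\tau\le e^{-\Phi/\tau}$. Therefore $\|F_j\|_{\overline\Omega}\le Cj^{4m}$, while $\Lambda_j(F_j)\to1$. It follows that
$$
2^{j/(2m)}\|\Lambda_j\|\to\infty .
$$
By the Banach--Steinhaus theorem, some $F\in\mathfrak m_p$ violates \eqref{eq:bounded}. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:main}]
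Let $\Omega$ be the domain just constructed. We first show that polynomials are dense in $A(\Omega)$. Taking Fej\'er means for the rotations $w\mapsto e^{i\vartheta}w$, we reduce to functions in $A(\Omega)$ of the form
$$
F=\sum_{|\gamma|=\nu}f_\gamma(x)w^\gamma,\qquad f_\gamma\in\mathcal O(B).
$$
For $r<1$ put $F_r=\sum f_\gamma(rx)w^\gamma$. Each $F_r$ is a uniform limit of polynomials on $\overline\Omega$.

Fix $r_1$ strictly between $r_0$ and the radius of $B$. On $\overline\Omega\cap\{|x|\le r_1\}$ it is clear that $F_r\to F$ uniformly as $r\to1$. If $(x,w)\in\overline\Omega$, $|x|\ge r_1$ and $r\ge r_0/r_1$, then $(rx,w)\in\overline\Omega$. So the convergence is uniform on this part too, by the uniform continuity of $F$. This proves the density.

Suppose now that $G_1,\dots,G_q$ generate $\mathfrak m_p$. Then the operator
$$
A(\Omega)^q\to\mathfrak m_p,\qquad(g_1,\dots,g_q)\mapsto\sum G_ig_i,
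$$
is surjective. Surjectivity is stable under perturbations of small norm. So we may replace the $G_i$ by polynomials vanishing at $p$. These lie in the ideal generated by the $z_i-p_i$. Hence \eqref{eq:G} is solvable in $A(\Omega)$ for every $F\in\mathfrak m_p$, which contradicts Theorem \ref{th:main}.
\end{proof}

\section{Appendix: The two-dimensional model}

We show the obstruction in its simplest form. Nothing here is used in the proofs above. For large $d$, let
$$
S=\{z\in\C^2:\ P^j(z)\to0\},
$$
and let $F_j$ be the second component of $P^j$. The set $S$ is a balanced domain with $P(S)\subset S$. Points with $\max\{|a|,|b|\}\ge3/2$ escape to infinity, so $|F_j|\le3/2$ on $S$.

\begin{proposition}
If $F_j=a\alpha+b\beta$ with $\alpha,\beta\in\mathcal O(S)$, then $\|\beta\|_S\ge(8/3)^j$.
\end{proposition}

\begin{proof}
Define $K_i$, $\Gamma_i$, $\cL$ and $\cL'$ as in Section 3, with $P$ in place of $T$ and $K_0=\{|a|,|b|\le2/3\}$. Then $K_i\subset S$, and \eqref{eq:norms} holds with the same proof. Now $\cL(ag)$ is a multiple of $a$, and $\cL(bg)=(a+b/8)\cL'g$. Since $\cL^jF_j=b$, we obtain
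$$
b=a\alpha'+b\beta'\ \text{ on }K_0,\qquad\|\beta'\|_{K_0}\le(3/8)^j\|\beta\|_S .
$$
On $\{a=0\}$ this forces $\beta'=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{As} P. Assouad, \emph{Plongements lipschitziens dans $\mathbb R^n$}, Bull. Soc. Math. France 111 (1983), 429--448.

\bibitem{BF1} U. Backlund and A. F\"allstr\"om, \emph{The Gleason problem for $A(\Omega)$}, New Zealand J. Math. 24 (1995), 17--22.

\bibitem{BF2} U. Backlund and A. F\"allstr\"om, \emph{Counterexamples to the Gleason problem}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 26 (1998), 595--603.

\bibitem{BP} E. Bedford and V. Pambuccian, \emph{Dynamics of shift-like polynomial diffeomorphisms of $\C^N$}, Conform. Geom. Dyn. 2 (1998), 45--55.

\bibitem{CFW} B.-Y. Chen, J. E. Forn\ae ss and J. Wu, \emph{Density in weighted Bergman spaces and Bergman completeness of Hartogs domains}, arXiv preprint, February 2024.

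\bibitem{Du} Y.-H. Du, \emph{Failure of bounded $\db$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.

\bibitem{FO} J. E. Forn\ae ss and N. \O vrelid, \emph{Finitely generated ideals in $A(\Omega)$}, Ann. Inst. Fourier 33 (1983), 77--85.

\bibitem{Gl} A. M. Gleason, \emph{Finitely generated ideals in Banach algebras}, J. Math. Mech. 13 (1964), 125--132.

\bibitem{Gr} M. Grang\'e, \emph{Diviseurs de Leibenson et probl\`eme de Gleason pour $H^\infty(\Omega)$ dans le cas convexe}, Bull. Soc. Math. France 114 (1986), 225--245.

\bibitem{He} G. M. Henkin, \emph{Approximation of functions in pseudoconvex domains and a theorem of Z. L. Leibenzon}, Bull. Acad. Polon. Sci. 19 (1971), 37--42.

\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{HW} L. H\"ormander and J. Wermer, \emph{Uniform approximation on compact sets in $\C^n$}, Math. Scand. 23 (1968), 5--21.

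\bibitem{HP} J. H. Hubbard and P. Papadopol, \emph{Superattractive fixed points in $\C^n$}, Indiana Univ. Math. J. 43 (1994), 321--365.

\bibitem{KN} N. Kerzman and A. Nagel, \emph{Finitely generated ideals in certain function algebras}, J. Funct. Anal. 7 (1971), 212--215.

\bibitem{LW} O. Lemmers and J. Wiegerinck, \emph{Solving the Gleason problem on linearly convex domains}, Math. Z. 240 (2002), 823--834.

\bibitem{Li} I. Lieb, \emph{Die Cauchy-Riemannschen Differentialgleichungen auf streng pseudokonvexen Gebieten}, Math. Ann. 190 (1970), 6--44.

\bibitem{No} A. Noell, \emph{The Gleason problem for domains of finite type}, Complex Variables Theory Appl. 4 (1985), 233--241.

\bibitem{OT} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987), 197--204.

\bibitem{Ov} N. \O vrelid, \emph{Generators of the maximal ideals of $A(\overline D)$}, Pacific J. Math. 39 (1971), 219--223.

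\bibitem{Si1} N. Sibony, \emph{Un exemple de domaine pseudoconvexe r\'egulier o\`u l'\'equation $\db u=f$ n'admet pas de solution born\'ee pour $f$ born\'ee}, Invent. Math. 62 (1980), 235--242.

\bibitem{Si2} N. Sibony, \emph{Probl\`eme de la couronne pour des domaines pseudoconvexes \`a bord lisse}, Ann. of Math. 126 (1987), 675--682.

\bibitem{Sk} H. Skoda, \emph{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972), 545--579.

\bibitem{Wh} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935), 514--517.

\end{thebibliography}

\end{document}
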